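\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\rho}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PRd}{\mathcal P_2(\mathbb R^d)}
\newcommand{\W}{\operatorname W}
\newcommand{\D}{\mathsf D}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dd}{\mathop{}\!\mathrm d}
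\newcommand{\midd}{\,|\,}
\newcommand{\Topt}{T_{\rho_0}^{\gamma}}

\title{Learning Monge maps with a dimension-free number of regressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We reduce optimal transport (OT) from an arbitrary source to a strongly log-concave target to least-squares regression. The scheme is explicit, sees the source only through samples, and imposes no convexity, gradient or Lipschitz constraint on the learned functions. We prove that it approaches the entropic OT plan exponentially fast, at a rate that depends neither on the dimension, nor on the source, nor on the regularization. Each regression only has to be accurate in mean square on its own training distribution. As a consequence, $\operatorname{poly}(1/\eta)$ regressions give an optimal plan to relative accuracy $\eta$, in every dimension and for every source of finite variance. They give the Monge map itself when the source has bounded Fisher information per coordinate. For a Gaussian target, polynomially many regressions produce a one-step generative model whose transport is nearly optimal. The proof rests on an inequality between regression residuals and mutual information.
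\end{abstract}

\maketitle

\section{Motivation and introduction}

\subsubsection*{Motivation}
The theory of diffusion models rests on a reduction. Whatever the data distribution, sampling from it takes polynomially many least-squares regressions, each accurate on its own training distribution \cite{CCL23,BDDD24}. The transport obtained in this way is in general not optimal \cite{LS22}. This article proves a reduction of the same kind for optimal transport.

Our starting point is the work of Dumont, Lacombe and Vialard \cite{DLV26}. For a source $\rho_0$ and a strongly log-concave target $\gamma$, they study the gradient flow of $T\mapsto H(T_*\rho_0\midd\gamma)$ constrained to the cone $K_{\rho_0}$ of gradients of convex functions. They show that it converges to the Monge map $\Topt$ at a dimension-free rate, with the aim of obtaining a method for high dimensions. Three obstacles separate this theorem from such a method. First, convergence is known only for the implicit discretization, each step of which is a variational problem over the cone. Second, the functional is infinite on singular sources. Third, the effect of learning from samples is left open. We keep their setting and change the dynamics so as to remove these obstacles.

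\subsubsection*{Drifting along the residual}
Let $X\sim\rho_0$ and $\gamma=e^{-V}$. Attach to $X$ a latent point $Z_0$ independent of $X$. At step $k$, fit a function $\widehat m_k$ that predicts $X$ from $Z_k$ by least squares, and set
\begin{equation}\label{eq:intro}
Y_k=Z_k+\tau\big(X-\widehat m_k(Z_k)\big),\qquad
Z_{k+1}=Y_k-h\nabla V(Y_k)+\sqrt{2h}\,\xi_k,
\end{equation}
with independent standard Gaussian vectors $\xi_k$. The latent point moves along the residual of the regression and then takes one Langevin step. Nothing in \eqref{eq:intro} enforces optimality, yet $Z_k$ approaches $\Topt(X)$.

\subsection{Contributions and outline}

Our main results are Theorems~\ref{thm:contraction} and~\ref{thm:monge}. We summarize them for the version of \eqref{eq:intro} with an exact Langevin step, which has a closed form when $\gamma$ is Gaussian. Dilating a marginal preserves the optimality of plans, so the normalization below costs nothing. It makes $\sqrt d$ the natural unit of length.

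\begin{theorem*}[Optimal transport reduces to regression]
Let $\gamma$ be $1$-log-concave, let $\rho_0$ be any probability measure on $\R^d$ with variance at most $d$, and let $0<\eta\le\frac12$.
\begin{enumerate}[$(i)$,leftmargin=*]
\item After $N=O(\eta^{-4}\log\frac1\eta)$ regressions, each with excess risk at most $\eta^4d$, the output $Z_N$ is within $7\eta\sqrt d$ in $L^2$ of a random variable $Z\sim\gamma$ such that
\[
\E|X-Z|^2\le\W_2(\rho_0,\gamma)^2+2\eta d.
\]
\item Suppose that $\rho_0$ has Fisher information at most $\kappa d$. After $N=O(\kappa\eta^{-8}\log\frac1\eta)$ regressions, run on a slightly noised copy of $X$ and each with excess risk at most $\eta^8d/(4\kappa)$,
\[
\big(\E|Z_N-\Topt(X)|^2\big)^{1/2}\le 9\eta\sqrt d.
\]
\end{enumerate}
The implied constants are universal.
\end{theorem*}

The source may be multimodal and need not satisfy any isoperimetric inequality. In $(i)$ it may also be discrete or carried by a manifold. No regularity of $\Topt$ or of the regression functions is assumed. We add three complements.
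\begin{itemize}[leftmargin=7mm]
\item For a Gaussian target, a single learned function $\widehat m_k$ is a generator for $\rho_0$ with nearly optimal transport cost. This takes a number of regressions linear in $d$ (Theorem~\ref{thm:generator}).
\item For the quadratic cost and strongly log-concave marginals, the logarithmic Sobolev inequality of Conforti, Lacker and Pal \cite{CLP23} holds for every value of the regularization (Proposition~\ref{prop:lsi}). They proved it for large values.
\item When both marginals are only bi-Lipschitz images of a Gaussian, estimating the OT cost to constant relative accuracy is NP-hard (Proposition~\ref{prop:hard}).
\end{itemize}

Like the guarantees for diffusion models, our theorem is a reduction. It does not say that the regressions are easy for every source. We have not optimized the exponents of $\eta$, and we report no experiments.

\subsubsection*{Outline}
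Section~\ref{sec:scheme} defines the scheme and proves its convergence to the entropic plan. Section~\ref{sec:monge} passes to Monge maps and to generators. Three auxiliary proofs are in Appendix~\ref{app}.

\subsection{Related works}

\subsubsection*{Flows on couplings}
Let $h\to0$ in \eqref{eq:intro} with $\eps=h/\tau$ fixed. The formal limit is
\begin{equation}\label{eq:sde}
\dd Z_t=\tfrac1\eps\big(X-\E[X\midd Z_t]\big)\dd t-\nabla V(Z_t)\dd t+\sqrt2\dd B_t .
\end{equation}
This is the projected Langevin dynamics of Conforti, Lacker and Pal \cite{CLP23} with one variable frozen. The idea of preserving a marginal by subtracting a conditional expectation is theirs. They prove exponential convergence for large $\eps$, under convexity-type assumptions on both marginals. A noiseless version is studied in \cite{SMG24}, and the convexity of the entropy on couplings of log-concave measures in \cite{CL25}. Our treatment of the Langevin step follows Durmus, Majewski and Miasojedow \cite{DMM19}. The new ingredient is Lemma~\ref{lem:replica}, which gives convergence for every $\eps$ and every source.

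\subsubsection*{Optimal transport by repeated regression}
Exact Sinkhorn iterations have dimension-free sublinear rates \cite{Leg21}, and exponential rates under log-concavity assumptions \cite{CDV24,CCGT24}. Their implementation by regression \cite{DTHD21} trains a model under one marginal and runs it from another, so a small training error does not by itself control the next iterate. Rectified flows \cite{Liu22} and iterative Markovian fitting \cite{SDCD23} avoid this shift. However, rectification can stop at nonoptimal plans \cite{HCD25}, and the rates of \cite{GCD25} for Markovian fitting require a large regularization and convexity-type assumptions on the marginals. To our knowledge, no earlier scheme is known to reach a nearly optimal plan from an arbitrary source with polynomially many inexact regressions. Statistical work on Monge maps, such as \cite{HR21,VMRBV21}, counters the dimension by assuming smoothness instead.

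\subsubsection*{Drifting generative models}
Drifting models \cite{DLLDH26} train a one-step generator by moving its outputs along a field built from a kernel. For such fields and their Sinkhorn analogue, available results include local convergence \cite{SA26}, convergence between Gaussians \cite{HL26}, and long-time error bounds \cite{Fen26}. In \eqref{eq:intro} it is the latent points that drift, and the guarantee is global.

\subsection*{Notation}
We write $|\cdot|$ for the Euclidean norm, $\|U\|=(\E|U|^2)^{1/2}$ for a random vector $U$, and $\Var(\law U)=\|U-\E U\|^2$. The relative entropy is $H(\mu\midd\nu)$, and $\Ent(\mu)=\int\mu\log\mu$. The Fisher information is $J(\mu)=\int|\nabla\log\mu|^2\dd\mu$. The mutual information is $I(X;Z)=H(\law(X,Z)\midd\law X\otimes\law Z)$.

Throughout, $X\sim\rho_0\in\PRd$. The target $\gamma=e^{-V}\dd z$ is a \emph{$\lambda$-log-concave} probability measure with $\lambda>0$, meaning that $V:\R^d\to\R\cup\{\infty\}$ is lower semicontinuous and $\lambda$-convex. In particular $\Var(\gamma)\le d/\lambda$.

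\subsection{Technical background}

\subsubsection{The fibered distance}
Let $\pi,\pi'$ be plans with finite second moments and first marginal $\rho_0$. Write $\pi_x,\pi'_x$ for their conditional laws given $x$, and set
\[
\D(\pi,\pi')^2=\int\W_2(\pi_x,\pi'_x)^2\dd\rho_0(x).
\]
This distance is the minimum of $\|Z-Z'\|$ over triples with $(X,Z)\sim\pi$ and $(X,Z')\sim\pi'$. The minimum is attained by measurable selection \cite[Corollary~5.22]{Vil09}. On plans induced by maps, $\D$ is the $L^2_{\rho_0}$ distance used in \cite{DLV26}. If $(X,Z)\sim\pi$, the chain rule gives
\begin{equation}\label{eq:chain}
\int H(\pi_x\midd\gamma)\dd\rho_0(x)=I(X;Z)+H(\law Z\midd\gamma).
\end{equation}

\subsubsection{Entropic optimal transport}
For $\eps>0$, the \emph{entropic plan} $\pi^\eps$ is the unique maximizer of
\begin{equation}\label{eq:eot}
\E\langle X,Z\rangle-\eps I(X;Z)
\end{equation}
among couplings of $\rho_0$ and $\gamma$. Its density with respect to $\rho_0\otimes\gamma$ is $\exp\big((\langle x,z\rangle-\phi(x)-\psi(z))/\eps\big)$, with $\phi\in L^1_{\rho_0}$ and $\psi\in L^1_\gamma$ \cite[Theorem~4.2]{Nut22}. The marginal constraint allows us to take
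\[
\psi(z)=\eps\log\int e^{(\langle x,z\rangle-\phi(x))/\eps}\dd\rho_0(x)\qquad\text{for all }z.
\]
Thus $\psi$ is convex, and likewise $\phi$. The symbol $Z^\eps$ always denotes a random variable with $(X,Z^\eps)\sim\pi^\eps$, and $I_\eps=I(X;Z^\eps)$. Comparing with the product coupling in \eqref{eq:eot} gives
\begin{equation}\label{eq:Ieps}
\eps I_\eps\le\sqrt{\Var(\rho_0)\,d/\lambda}.
\end{equation}

\subsubsection{Log-concave measures}
We use four known facts.
\begin{enumerate}[(F1),leftmargin=*]
\item The Wasserstein gradient flow of $H(\cdot\midd\gamma)$ from $\mu\in\PRd$ is $\mu_t=\mu P_t$, where $P_t$ is the Markov semigroup of the Langevin diffusion. Along it $H(\mu_t\midd\gamma)$ is nonincreasing and, for all $\nu\in\PRd$ and a.e.~$t>0$,
\[
\tfrac{\dd}{\dd t}\W_2(\mu_t,\nu)^2+\lambda\W_2(\mu_t,\nu)^2\le2H(\nu\midd\gamma)-2H(\mu_t\midd\gamma).
\]
The same holds for $\Ent$ and the heat flow, with $\lambda=0$. See \cite[Chapter~11]{AGS08} and \cite{ASZ09}.
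\item If $e^{-U}$ is a probability density on $\R^d$ and $U$ is convex, then $\int Ue^{-U}\le\inf U+d$ \cite{Fra97}.
\item If $\rho_0$ is absolutely continuous and $S\in L^2_{\rho_0}$ is the gradient of a convex function, then
\[
\tfrac\lambda2\|S(X)-\Topt(X)\|^2\le H(S_*\rho_0\midd\gamma).
\]
Indeed, the right-hand side is $\lambda$-convex on $K_{\rho_0}$ and has its minimum $0$ at $\Topt$ \cite[Section~9.3]{AGS08}. This convexity is the basis of \cite{DLV26}.
\item If $\rho=e^{-U}\in\PRd$ with $U$ smooth and $\nabla^2U\le\beta\operatorname{Id}$, then $T_\rho^\gamma$ is $\sqrt{\beta/\lambda}$-Lipschitz. This is Caffarelli's theorem \cite{Caf00}, in the form stated in \cite{CP23} for smooth $V$. The general case follows by approximating $V$, since the bound passes to the limit.
\end{enumerate}

\section{The residual drifting scheme}\label{sec:scheme}

We define the scheme in Section~\ref{sec:def}, prove the key inequality in Section~\ref{sec:replica}, and deduce convergence in Section~\ref{sec:conv}.

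\subsection{Definition of the scheme}\label{sec:def}

\begin{definition}[Langevin step]\label{def:step}
Let $0<h<1/\lambda$. A \emph{Langevin step} is one of the following Markov kernels $P$, where $\xi\sim N(0,\operatorname{Id})$.
\begin{enumerate}[(a),leftmargin=*]
\item \emph{Exact step.} $P=P_t$ with $e^{-\lambda t}=1-\lambda h$. In this case we set $L=0$. For $\gamma=N(0,\operatorname{Id})$ and $\lambda=1$, the step is $y\mapsto(1-h)y+\sqrt{2h-h^2}\,\xi$.
\item \emph{Explicit step.} $\nabla V$ is $L$-Lipschitz, $h\le1/L$, and the step is $y\mapsto y-h\nabla V(y)+\sqrt{2h}\,\xi$.
\end{enumerate}
\end{definition}

Both kernels satisfy the following inequality, which in case (b) is due to \cite{DMM19}. We recall the proof in Appendix~\ref{app:evi}.

\begin{lemma}[One Langevin step]\label{lem:evi}
For all $\mu,\nu\in\PRd$,
\[
\W_2(\mu P,\nu)^2+2hH(\mu P\midd\gamma)\le(1-\lambda h)\W_2(\mu,\nu)^2+2hH(\nu\midd\gamma)+2Ldh^2 .
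\]
\end{lemma}

\begin{definition}[Residual drifting]\label{def:scheme}
Fix $\eps>0$ and a Langevin step $P$, and put $\tau=h/\eps$. Let $Z_0$ be either the minimizer of $V$ or a sample of $\gamma$ independent of $X$. Given measurable functions $\widehat m_k:\R^d\to\R^d$, define
\begin{equation}\label{eq:scheme}
Y_k=Z_k+\tau\big(X-\widehat m_k(Z_k)\big),\qquad Z_{k+1}\sim P(Y_k,\cdot),
\end{equation}
with fresh randomness at each step. We write
\[
\pi_k=\law(X,Z_k),\qquad m_k(z)=\E[X\midd Z_k=z],\qquad \delta_k=\|\widehat m_k(Z_k)-m_k(Z_k)\|.
\]
\end{definition}

The number $\delta_k^2$ is the excess risk of $\widehat m_k$ in the problem $\min_m\E|X-m(Z_k)|^2$. This problem is posed under the law that the scheme actually produces, earlier errors included. Training pairs for it are obtained by running the first $k$ steps on samples of $\rho_0$.

\subsection{The replica inequality}\label{sec:replica}

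The next lemma bounds the effect of the residual on the distance to the entropic plan. It does not use log-concavity.

\begin{lemma}[Replica inequality]\label{lem:replica}
Let $(X,Z,Z^\eps)$ be any triple with $(X,Z^\eps)\sim\pi^\eps$ and $Z\in L^2$. Then
\begin{equation}\label{eq:replica}
\E\big\langle X-\E[X\midd Z],\,Z-Z^\eps\big\rangle\le\eps\big(I(X;Z)-I_\eps\big).
\end{equation}
\end{lemma}

\begin{proof}
Given $Z$, draw a replica $X'$ from the conditional law of $X$ given $Z$, conditionally independently of $(X,Z^\eps)$. The residual is orthogonal to $Z$, and $\E[X'\midd Z,Z^\eps]=\E[X\midd Z]$. So the left-hand side of \eqref{eq:replica} equals
\[
\E\langle X',Z^\eps\rangle-\E\langle X,Z^\eps\rangle .
\]
The pair $(X',Z^\eps)$ is a coupling of $\rho_0$ and $\gamma$. By the optimality of $\pi^\eps$ in \eqref{eq:eot}, this difference is at most $\eps\big(I(X';Z^\eps)-I_\eps\big)$.

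Finally, $X'\to Z\to Z^\eps$ is a Markov chain, and $(X',Z)$ has the law of $(X,Z)$. The data processing inequality gives $I(X';Z^\eps)\le I(X';Z)=I(X;Z)$.
\end{proof}

\subsection{Convergence of the scheme}\label{sec:conv}

The right-hand side of \eqref{eq:replica} has no sign. However, Lemma~\ref{lem:evi}, applied conditionally on $X$, produces the same difference of informations with the opposite sign. The two contributions telescope, and the contraction due to $\lambda$ remains.

\begin{theorem}[Convergence to the entropic plan]\label{thm:contraction}
Let $\rho_0\in\PRd$, let $M^2=\Var(\rho_0)$, and let $\gamma$ be $\lambda$-log-concave. Run the scheme \eqref{eq:scheme} with any $\eps>0$, and suppose that $\delta_j\le\delta$ for all $j<k$. Then
\begin{equation}\label{eq:main}
\D(\pi_k,\pi^\eps)\le e^{-\lambda hk/2}\sqrt{\frac{2d}\lambda}+\frac{2\delta}{\lambda\eps}+B,
\qquad\text{where}\quad
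B^2=h\Big(\frac{M^2}{\lambda\eps^2}+\frac{2M}{\eps}\sqrt{\frac d\lambda}+\frac{2Ld}\lambda\Big).
\end{equation}
\end{theorem}

\begin{proof}
Put $D_k=\D(\pi_k,\pi^\eps)$, $I_k=I(X;Z_k)$ and $r_k=\|X-m_k(Z_k)\|^2\le M^2$. The Lyapunov function is
\[
\Psi_k=\big(D_k^2+2hI_k\big)^{1/2}.
\]
We have $I_0=0$ and $D_0^2\le2d/\lambda$. When $Z_0\sim\gamma$, this follows from $\Var(\gamma)\le d/\lambda$. When $Z_0$ minimizes $V$, it follows from (F2), since $\frac\lambda2|z-Z_0|^2\le V(z)-\min V$. We now bound $\Psi_{k+1}$ in terms of $\Psi_k$. This also shows by induction that all the quantities involved are finite.

\smallskip\noindent
$(i)$ \emph{The drift.}
Choose $Z^\eps$ such that $\|Z_k-Z^\eps\|=D_k$, and let $\Delta_k=\widehat m_k(Z_k)-m_k(Z_k)$. Then
\[
Y_k-Z^\eps=(Z_k-Z^\eps-\tau\Delta_k)+\tau\big(X-m_k(Z_k)\big).
\]
The residual $X-m_k(Z_k)$ is orthogonal to $\Delta_k$, which is a function of $Z_k$. Expanding the square and using Lemma~\ref{lem:replica} with $\tau\eps=h$, we get
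\begin{align}
\|Y_k-Z^\eps\|^2&\le(D_k+\tau\delta)^2+2h(I_k-I_\eps)+\tau^2r_k\notag\\
&\le(\Psi_k+\tau\delta)^2-2hI_\eps+\tau^2M^2 .\label{eq:drift}
\end{align}

\smallskip\noindent
$(ii)$ \emph{The Langevin step.}
Apply Lemma~\ref{lem:evi} to $\mu=\law(Y_k\midd X=x)$ and $\nu=\pi^\eps_x$. Here $\mu P=(\pi_{k+1})_x$. Integrating in $x$ and using \eqref{eq:chain} on both sides gives
\[
D_{k+1}^2+2hI_{k+1}\le(1-\lambda h)\|Y_k-Z^\eps\|^2+2hI_\eps+2Ldh^2 .
\]
On the left we have dropped the nonnegative term $2hH(\law Z_{k+1}\midd\gamma)$.

\smallskip\noindent
$(iii)$ \emph{The recursion.}
Let $\theta=\sqrt{1-\lambda h}$. Inserting \eqref{eq:drift} and then \eqref{eq:Ieps} yields
\begin{align*}
\Psi_{k+1}^2&\le\theta^2(\Psi_k+\tau\delta)^2+\tau^2M^2+2\lambda h^2I_\eps+2Ldh^2\\
&\le\theta^2(\Psi_k+\tau\delta)^2+(1-\theta^2)B^2 .
\end{align*}
Define $u_0=D_0$, $v_0=0$, and
\[
u_{k+1}=\big(\theta^2u_k^2+(1-\theta^2)B^2\big)^{1/2},\qquad v_{k+1}=\theta(v_k+\tau\delta).
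\]
By induction and the triangle inequality in $\R^2$, we have $\Psi_k\le u_k+v_k$. Moreover,
\[
u_k\le\theta^kD_0+B,\qquad v_k\le\frac{\tau\delta}{1-\theta}\le\frac{2\tau\delta}{\lambda h}=\frac{2\delta}{\lambda\eps}.
\]
Since $D_k\le\Psi_k$, this proves \eqref{eq:main}.
\end{proof}

\begin{remark}[Why no regularity is needed]
The functions $m_k$ and $\widehat m_k$ are only evaluated at $Z_k$, and they are never differentiated. The iterates are not compared with the flow \eqref{eq:sde}, and the law of $Z_k$ is not assumed to be $\gamma$. This is how the scheme avoids the lack of smoothness that obstructs the explicit scheme of \cite[Section~3.1]{DLV26}.
\end{remark}

\begin{corollary}[Choice of parameters]\label{cor:param}
Let $\lambda=1$, $\Var(\rho_0)\le2d$, $0<\eps\le1$ and $0<\eta\le\frac12$. Suppose that
\begin{equation}\label{eq:param}
h\le\eta^2\min\{\eps^2,1/L\},\qquad N=\big\lceil\tfrac2h\log\tfrac1\eta\big\rceil,\qquad\delta_k\le\eta\eps\sqrt d\quad\text{at every step}.
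\end{equation}
Then $\D(\pi_k,\pi^\eps)\le4\sqrt d$ for all $k$, and $\D(\pi_k,\pi^\eps)\le7\eta\sqrt d$ for all $k\ge N$.
\end{corollary}

\begin{proof}
Here $B^2\le(4+2\sqrt2)\eta^2d$, so \eqref{eq:main} gives $\D(\pi_k,\pi^\eps)\le(\sqrt2\,e^{-hk/2}+5\eta)\sqrt d$.
\end{proof}

\subsection{Link with projected Langevin dynamics}

Lemma~\ref{lem:replica} also has a static consequence. Let $(X,Z)\sim\pi$ be a coupling of $\rho_0$ and $\gamma$. Suppose that the densities $\dd\pi_x/\dd\gamma$ are weakly differentiable and that the conditional score $s(x,z)=\nabla_z\log(\dd\pi_x/\dd\gamma)(z)$ lies in $L^2_\pi$. Set
\[
\mathcal J(\pi)=\big\|s(X,Z)-\tfrac1\eps\big(X-\E[X\midd Z]\big)\big\|^2 .
\]
For smooth densities, $\mathcal J$ is one of the two nonnegative terms in the projected Fisher information of \cite{CLP23}, which governs the entropy dissipation of their dynamics. The following result is proved in Appendix~\ref{app:lsi}.

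\begin{proposition}[A logarithmic Sobolev inequality on couplings]\label{prop:lsi}
Let $V$ be smooth. For every $\eps>0$ and every such $\pi$, we have $\D(\pi,\pi^\eps)^2\le4\mathcal J(\pi)/\lambda^2$. If moreover $\rho_0$ is supported in a ball of radius $R$, or is $R^{-2}$-log-concave, then
\[
H(\pi\midd\pi^\eps)\le\Big(\frac1\lambda+\frac{8R^2}{\lambda^2\eps^2}\Big)\mathcal J(\pi).
\]
\end{proposition}

\section{From entropic plans to Monge maps}\label{sec:monge}

The error terms in Theorem~\ref{thm:contraction} are polynomial in $1/\eps$, so we can afford to take $\eps$ small. We first bound the resulting bias.

\subsection{Two stability estimates}

The first estimate applies (F2) conditionally on $X$, in the manner of the analysis of simulated annealing in \cite{KV06}. Its second half is a standard argument; see \cite{Gig11}.

\begin{lemma}[Entropic bias]\label{lem:bias}
For every $\rho_0\in\PRd$,
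\[
\|X-Z^\eps\|^2\le\W_2(\rho_0,\gamma)^2+2\eps d.
\]
If $\Topt=\nabla\varphi$, with $\varphi$ convex and $\nabla\varphi$ $\ell$-Lipschitz on $\R^d$, then $\|Z^\eps-\Topt(X)\|^2\le2\ell\eps d$.
\end{lemma}

\begin{proof}
For $\rho_0$-a.e.~$x$, the law $\pi^\eps_x$ has density $e^{-U_x}$, where
\[
U_x(z)=V(z)+\big(\phi(x)+\psi(z)-\langle x,z\rangle\big)/\eps
\]
is convex in $z$. Let $(X,Z^0)$ be an optimal coupling of $\rho_0$ and $\gamma$. By (F2),
\[
\E\,U_X(Z^\eps)\le\E\,U_X(Z^0)+d.
\]
The terms in $V$, $\phi$ and $\psi$ are integrable and cancel, since the two couplings have the same marginals. Hence $\E\langle X,Z^0-Z^\eps\rangle\le\eps d$, which is the first claim.

For the second claim, the Lipschitz bound gives
\[
\varphi(x)+\varphi^*(z)-\langle x,z\rangle\ge\frac1{2\ell}|z-\nabla\varphi(x)|^2 .
\]
The left-hand side vanishes at $(X,Z^0)$. Its expectation at $(X,Z^\eps)$ therefore equals $\E\langle X,Z^0-Z^\eps\rangle$, which is at most $\eps d$.
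\end{proof}

The Monge map need not be Lipschitz. It becomes so after adding noise to the source, and this changes it little.

\begin{lemma}[Adding noise to the source]\label{lem:noise}
Let $\lambda=1$ and $\Ent(\rho_0)<\infty$. Let $X_\sigma=X+\sigma\xi$, with $\xi\sim N(0,\operatorname{Id})$ independent of $X$. Denote by $\rho_\sigma$ its law and by $T_\sigma$ the Monge map from $\rho_\sigma$ to $\gamma$. Then $T_\sigma$ is $\sigma^{-1}$-Lipschitz, and
\[
\|T_\sigma(X_\sigma)-\Topt(X)\|^2\le2\big(\Ent(\rho_0)-\Ent(\rho_\sigma)\big)\le\sigma^2J(\rho_0).
\]
The middle term tends to $0$ with $\sigma$, even if $J(\rho_0)=\infty$.
\end{lemma}

\begin{proof}
We have $-\nabla^2\log\rho_\sigma(y)=\sigma^{-2}\operatorname{Id}-\sigma^{-4}\operatorname{Cov}(X\midd X_\sigma=y)$, so (F4) gives the Lipschitz bound.

For each $u\in\R^d$, the map $S_u=T_\sigma(\cdot+\sigma u)$ is the gradient of a convex function. The measure $(S_u)_*\rho_0$ is the law of $T_\sigma(X_\sigma)$ given $\xi=u$, and the unconditional law is $\gamma$. Applying (F3) to $S_u$ and averaging over $u=\xi$ gives
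\[
\tfrac12\|T_\sigma(X_\sigma)-\Topt(X)\|^2\le I\big(\xi;T_\sigma(X_\sigma)\big)\le I(\xi;X_\sigma)=\Ent(\rho_0)-\Ent(\rho_\sigma).
\]
By de Bruijn's identity, the last quantity equals $\frac12\int_0^{\sigma^2}J(\rho_{\sqrt t})\dd t$, and convolution decreases $J$. Finally, this quantity is nonnegative and $\Ent$ is lower semicontinuous for $\W_2$, so it tends to $0$ with $\sigma$.
\end{proof}

\subsection{Learning the Monge map}

\begin{theorem}[Dimension-free number of regressions]\label{thm:monge}
Let $\gamma$ be $1$-log-concave, let $\Var(\rho_0)\le d$, and let $0<\eta\le\frac12$. In each case below, run the scheme under \eqref{eq:param} with the largest allowed $h$, so that
\[
N=O\big((\eps^{-2}+L)\,\eta^{-2}\log\tfrac1\eta\big).
\]
\begin{enumerate}[$(i)$,leftmargin=*]
\item \emph{Arbitrary source.} Take $\eps=\eta$. On an extension of the probability space there is $Z\sim\gamma$ with
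\[
\|Z_N-Z\|\le7\eta\sqrt d\qquad\text{and}\qquad\|X-Z\|^2\le\W_2(\rho_0,\gamma)^2+2\eta d .
\]
\item \emph{Lipschitz Monge map.} Suppose that $\Topt$ is $\ell$-Lipschitz as in Lemma~\ref{lem:bias}, with $\ell\ge1$. Take $\eps=\eta^2/(2\ell)$. Then
\[
\|Z_N-\Topt(X)\|\le8\eta\sqrt d.
\]
\item \emph{Source of finite entropy.} Choose $0<\sigma\le1$ with $\Ent(\rho_0)-\Ent(\rho_\sigma)\le\eta^2d/2$. Run the scheme on $X_\sigma$ with $\eps=\eta^2\sigma/2$. Then
\[
\|Z_N-\Topt(X)\|\le9\eta\sqrt d .
\]
If $J(\rho_0)\le\kappa d$, one can take $\sigma=\eta/\sqrt\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(i)$ Take for $Z$ a variable $Z^\eps$ that realizes $\D(\pi_N,\pi^\eps)$. Then apply Corollary~\ref{cor:param} and Lemma~\ref{lem:bias}.

$(ii)$ For the same choice of $Z^\eps$, Lemma~\ref{lem:bias} gives $\|Z^\eps-\Topt(X)\|\le\eta\sqrt d$. Conclude by the triangle inequality.

$(iii)$ We have $\Var(\rho_\sigma)\le2d$, so the proof of $(ii)$ applies to $\rho_\sigma$ with $\ell=1/\sigma$. It gives $\|Z_N-T_\sigma(X_\sigma)\|\le8\eta\sqrt d$. Lemma~\ref{lem:noise} adds at most $\eta\sqrt d$. For the last claim, the Cram\'er--Rao inequality $J(\rho_0)\Var(\rho_0)\ge d^2$ shows that $\kappa\ge1$. So $\sigma=\eta/\sqrt\kappa$ is at most $1$, and it is admissible by Lemma~\ref{lem:noise}.
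\end{proof}

The trained scheme can be run on any new point $x$, and is then a randomized approximation of $\Topt(x)$. A deterministic map is obtained by one more regression, of $Z_N$ on $X$. Indeed, by Jensen's inequality, $\E[Z_N\midd X]$ also satisfies the bounds in $(ii)$ and $(iii)$.

\begin{remark}[Finitely many samples]
Suppose that $|X|\le R$. Let $\mathcal M$ be a finite class of functions bounded by $R$, for instance clipped networks with quantized weights. At step $k$, let $\widehat m_k$ minimize the empirical square loss over $\mathcal M$ on $n$ fresh pairs. Given the earlier training data, these pairs are i.i.d.\ with law $\pi_k$, and the loss takes values in $[0,4R^2]$. By Hoeffding's inequality and a union bound, with probability at least $1-p$,
\[
\delta_k^2\le\min_{m\in\mathcal M}\|m(Z_k)-m_k(Z_k)\|^2+8R^2\sqrt{\frac{\log(2N|\mathcal M|/p)}{2n}}\qquad\text{for all }k<N .
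\]
Theorem~\ref{thm:contraction} applies conditionally on the training data. When $R^2=O(d)$, the sample size needed for \eqref{eq:param} depends on $d$ only through $\log|\mathcal M|$ and $\log N$, provided that the approximation term is small enough.
\end{remark}

\begin{remark}[Targets that are only log-concave]
Let $\gamma$ be any log-concave density, for instance uniform on a convex body. Normalize so that $\int|z|^4\dd\gamma\le d^2$ and $\E|X|^2\le d$. Put $u=\lambda|z|^2/2$ and $\gamma_\lambda\propto e^{-u}\gamma$. Talagrand's inequality for $\gamma_\lambda$, which is (F3) with source $\gamma_\lambda$, gives
\[
\W_2(\gamma,\gamma_\lambda)^2\le\frac2\lambda\Big(\int u\dd\gamma+\log\int e^{-u}\dd\gamma\Big)\le\frac1\lambda\int u^2\dd\gamma\le\frac{\lambda d^2}4 .
\]
Apply Theorem~\ref{thm:contraction} to $\gamma_\lambda$ with exact steps and
\[
\lambda=\eta^2/d,\qquad\eps=\eta,\qquad h=\eta^6/d,\qquad\delta=\eta^4/\sqrt d.
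\]
With Lemma~\ref{lem:bias}, this gives the conclusion of Theorem~\ref{thm:monge}\,$(i)$ for $\gamma$, up to universal constants, after $O(d^2\eta^{-8}\log\frac d\eta)$ regressions.
\end{remark}

\subsection{One-step generation}

Generative modeling uses the reverse direction, from $\gamma$ to $\rho_0$. The regression functions already go in that direction. Since they are only controlled under the law of $Z_k$, feeding them Gaussian inputs requires this law to be close to $\gamma$ in total variation. That costs a factor $d$ in the number of steps.

\begin{theorem}[A nearly optimal one-step generator]\label{thm:generator}
Let $\gamma=N(0,\operatorname{Id})$, let $\Var(\rho_0)\le d$, and let $0<\eta\le\frac12$. Run $2N$ steps of the scheme from $Z_0\sim\gamma$, with the exact Langevin step and
\[
\eps=\eta^2,\qquad h=\eta^4\min\{\eta^2,1/d\},\qquad N=\big\lceil\tfrac2h\log\tfrac1\eta\big\rceil,\qquad\delta_k\le\eta^3 .
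\]
For at least half of the indices $k\in\{N,\dots,2N-1\}$, there is a plan $\bar\pi_k$ such that
\[
\operatorname{TV}\big((\widehat m_k,\id)_*\gamma,\bar\pi_k\big)\le5\eta\qquad\text{and}\qquad\W_2(\bar\pi_k,\pi^\eps)\le12\eta\sqrt d .
\]
Here $\pi^\eps$ has marginals $\rho_0$ and $\gamma$, and its cost is at most $\W_2(\rho_0,\gamma)^2+2\eta^2d$.
\end{theorem}

\begin{proof}
Put $\delta=\eta^3$, and keep the notation $r_k$ and $\Delta_k$ from the proof of Theorem~\ref{thm:contraction}. Corollary~\ref{cor:param} applies and gives $\|Z_k\|\le5\sqrt d$ for all $k$. Note that $h\le1/64$ and $Nh\ge1$.

\smallskip\noindent
$(i)$ \emph{The residuals are small.}
Let $c_k=\E\langle X-\E X,Z_k\rangle$, so that $c_0=0$ and $|c_k|\le5d$. Since $\E\langle X-\E X,X-m_k(Z_k)\rangle=r_k$, the form of the Gaussian step gives
\[
\frac{c_{k+1}}{1-h}\ge c_k+\tau r_k-\tau\delta\sqrt d .
\]
Summing over $k<2N$ and using $h/\tau=\eta^2$, we obtain
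\begin{equation}\label{eq:res}
\frac1N\sum_{k<2N}r_k\le\frac{5d}{N\tau}+\frac{10hd}{(1-h)\tau}+2\delta\sqrt d\le18\eta^2d .
\end{equation}

\smallskip\noindent
$(ii)$ \emph{The latent law stays nearly Gaussian.}
Let $w_k=\W_2(\law Z_k,\gamma)$ and $H_k=H(\law Z_k\midd\gamma)$. Couple $G\sim\gamma$ optimally with $Z_k$, conditionally independently of $X$ given $Z_k$. The residual $X-m_k(Z_k)$ is orthogonal to $Z_k-G-\tau\Delta_k$, so
\[
\|Y_k-G\|^2\le(w_k+\tau\delta)^2+\tau^2r_k\le\frac{w_k^2}{1-h}+\frac{\tau^2\delta^2}h+\tau^2r_k .
\]
Lemma~\ref{lem:evi} with $\nu=\gamma$ then yields
\[
w_{k+1}^2+2hH_{k+1}\le w_k^2+\tau^2\delta^2/h+\tau^2r_k.
\]
Summing from $w_0=0$ and using \eqref{eq:res},
\[
\frac1N\sum_{k=1}^{2N}H_k\le\frac{\delta^2}{\eps^2}+9\tau d\le10\eta^2 .
\]

\smallskip\noindent
$(iii)$ \emph{Conclusion.}
By Markov's inequality, at least half of the indices $k\in\{N,\dots,2N-1\}$ satisfy both
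\[
\|X-\widehat m_k(Z_k)\|^2=r_k+\delta_k^2\le76\eta^2d\qquad\text{and}\qquad H_k\le40\eta^2.
\]
For such $k$, let $\bar\pi_k=\law(\widehat m_k(Z_k),Z_k)$. Pinsker's inequality gives the total variation bound. Corollary~\ref{cor:param} gives $\W_2(\bar\pi_k,\pi^\eps)^2\le(76+49)\eta^2d$. The bound on the cost of $\pi^\eps$ is Lemma~\ref{lem:bias}.
\end{proof}

\subsection{On the log-concavity of the target}

In sampling, log-concavity can often be relaxed to a logarithmic Sobolev inequality. The next result, proved in Appendix~\ref{app:hard}, indicates that transport is different.

\begin{proposition}[Hardness without a log-concave marginal]\label{prop:hard}
There are universal constants $c,C>0$ for which the following problem is NP-hard. The input is a pair of diffeomorphisms $F_+,F_-$ of $\R^d$ which, like their inverses, are $C$-Lipschitz and given by explicit formulas. The task is to estimate $\W_2\big(F_{+*}N(0,\operatorname{Id}),F_{-*}N(0,\operatorname{Id})\big)^2$ within $cd$.
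\end{proposition}

These marginals have explicit densities and dimension-free logarithmic Sobolev constants. The proposition is not a lower bound on the number of regressions. It shows that any extension of Theorem~\ref{thm:monge}\,$(i)$ to such targets would solve a worst-case NP-hard problem with a bounded number of regressions, each accurate only on average.

\appendix
\section{Omitted proofs}\label{app}

\subsection{One Langevin step}\label{app:evi}
\begin{proof}[Proof of Lemma~\ref{lem:evi}]
For the exact step, multiply (F1) at time $s$ by $e^{\lambda s}$ and integrate over $(0,t)$. Since the entropy is nonincreasing,
\[
e^{\lambda t}\W_2(\mu_t,\nu)^2-\W_2(\mu,\nu)^2\le2\,\frac{e^{\lambda t}-1}\lambda\big(H(\nu\midd\gamma)-H(\mu_t\midd\gamma)\big).
\]
Multiplying by $e^{-\lambda t}=1-\lambda h$ gives the claim.

For the explicit step, let $y^+=y-h\nabla V(y)$, and let $\mu^+$ be the image of $\mu$ under this map. Strong convexity and the descent inequality $V(y^+)\le V(y)-\frac h2|\nabla V(y)|^2$ give
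\[
|y^+-z|^2+2h\big(V(y^+)-V(z)\big)\le(1-\lambda h)|y-z|^2 .
\]
Integrate this against an optimal coupling of $\mu$ and $\nu$. Next, (F1) for the heat flow gives
\[
\W_2(\mu P,\nu)^2+2h\big(\Ent(\mu P)-\Ent(\nu)\big)\le\W_2(\mu^+,\nu)^2 .
\]
Finally, $\int V\dd(\mu P)\le\int V\dd\mu^++Ldh$ because $\nabla V$ is $L$-Lipschitz. Since $H(\cdot\midd\gamma)=\Ent+\int V$, these three inequalities combine to give the claim.
\end{proof}

\subsection{The logarithmic Sobolev inequality on couplings}\label{app:lsi}
\begin{proof}[Proof of Proposition~\ref{prop:lsi}]
Write $D=\D(\pi,\pi^\eps)=\|Z-Z^\eps\|$ and $m(z)=\E[X\midd Z=z]$. Let $e=s(X,Z)-(X-m(Z))/\eps$, so that $\mathcal J=\|e\|^2$. The information $I=I(X;Z)$ is finite by the logarithmic Sobolev inequality for $\gamma$. Apply the subgradient inequality for the $\lambda$-convex functional $H(\cdot\midd\gamma)$ \cite[Section~10.1.1 and Theorem~10.4.9]{AGS08} to $\pi_x$ and $\pi^\eps_x$. Integrating in $x$ gives
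\begin{equation}\label{eq:tangent}
I-I_\eps+\tfrac\lambda2D^2\le\E\langle s(X,Z),Z-Z^\eps\rangle .
\end{equation}
By Lemma~\ref{lem:replica}, it follows that $\frac\lambda2D^2\le\E\langle e,Z-Z^\eps\rangle\le\sqrt{\mathcal J}\,D$. This is the first claim.

Let $m^\eps=\nabla\psi$, which is the regression function under $\pi^\eps$. By convexity,
\[
\E\langle m^\eps(Z),Z^\eps-Z\rangle\le\E\psi(Z^\eps)-\E\psi(Z)=0.
\]
The form of the density of $\pi^\eps$ gives $H\coloneqq H(\pi\midd\pi^\eps)=I-I_\eps-\frac1\eps\E\langle X,Z-Z^\eps\rangle$. Using \eqref{eq:tangent}, we deduce
\[
H\le\E\langle e,Z-Z^\eps\rangle-\tfrac\lambda2D^2+\tfrac1\eps\E\langle m(Z),Z^\eps-Z\rangle
\le\frac{\mathcal J}{2\lambda}+\frac D\eps\|m(Z)-m^\eps(Z)\| .
\]
We have $\|m(Z)-m^\eps(Z)\|^2\le2R^2H$, by comparing the conditional laws of $X$ given $z$ under $\pi$ and $\pi^\eps$. In the bounded case this is Pinsker's inequality. In the log-concave case it is Talagrand's inequality, which applies because $\phi$ is convex. Therefore
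\[
H\le\frac{\mathcal J}{2\lambda}+\frac H2+\frac{R^2D^2}{\eps^2},
\]
and the first claim concludes the proof.
\end{proof}

\subsection{Hardness without a log-concave marginal}\label{app:hard}
\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Consider a cubic graph with $n$ vertices and edge set $E$, and let $d=n+|E|=5n/2$. For some universal $c_0>0$, it is NP-hard to estimate the size $\mathrm{mc}$ of its maximum cut within $c_0n$ \cite{AK00}.

For $s\in\R^n$, put $f(s)=(s_is_j)_{ij\in E}$. Let $\mu_\pm$ be the law of $(0,\pm f(s))\in\R^n\times\R^E$, for $s$ uniform in $\{\pm1\}^n$. For sign vectors $s$ and $s'$, the number $|f(s)+f(s')|^2$ is four times the number of edges not cut by the coordinatewise product $ss'$. Hence
\[
\W_2(\mu_+,\mu_-)^2=4(|E|-\mathrm{mc}).
\]
Indeed, the lower bound holds pointwise, and it is attained by $s'=ss^\star$ for a maximum cut $s^\star$.

Now define, with $\tanh$ acting coordinatewise,
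\[
F_\pm(g,g')=\big(\sigma g,\ \sigma g'\pm f(\tanh(g/\sigma))\big),\qquad(g,g')\in\R^n\times\R^E .
\]
These maps are triangular, so their inverses are explicit. Since the graph is cubic, the maps and their inverses have Lipschitz constants that depend only on $\sigma$. The coupling $s=\operatorname{sign}g$ shows that
\[
\W_2\big(F_{\pm*}N(0,\operatorname{Id}),\mu_\pm\big)\le\omega(\sigma)\sqrt d,
\]
where $\omega$ does not depend on the graph and $\omega(\sigma)\to0$ as $\sigma\to0$. Fix a universal $\sigma$ so small that the squared distance between the two images is within $c_0n$ of $4(|E|-\mathrm{mc})$. Estimating this squared distance within $c_0n=\frac25c_0d$ then determines $\mathrm{mc}$ within $c_0n/2$.
\end{proof}

\end{document}
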